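# Thom polynomials of unstable multi-germs: counting singular projections in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $\mathcal A$-type of multi-germs $(\mathbb C^m,S)\to(\mathbb C^n,0)$, stable or not, has a Thom polynomial with integer coefficients. For corank one we compute these polynomials, by a single hypergeometric series, for all strata of the stratification given by Mather's stability criterion. As an application we obtain degrees of loci of singular viewpoints for projective varieties of arbitrary dimension.

## 1. Introduction

A family of maps between manifolds contains members with unstable singularities. Some occur at one point of the source. Others involve several points with the same image: two sheets become tangent, a crosscap crosses a sheet, or four sheets meet. This paper is about universal formulae for the loci of such events.

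Let $f:X\to Y$ be a proper family of maps with fibres of dimensions $m$ and $n$, and let $E$ and $F$ be the relative tangent bundles. Put $c'_i=c_i(F)$ and $\bar c_i=c_i(f^*F-E)$. For $(m,n)=(1,2)$, our formula for the class of ordered pairs of tangent branches is
$$2f_*(1)f_*(\bar c_1)-c_1'f_*(1)^2+f_*(c_1'\bar c_1-2\bar c_1^2-3\bar c_2).$$
Applied to the projections of a space curve of degree $d$ and genus $g$, it gives twice the classical degree $2(d-3)(d+g-1)$ of the surface of stationary bisecants.

Two parts of the theory behind such formulae are available.

- For *unstable mono-germs*, Thom polynomials exist by the argument of Thom and Haefliger–Kosinski. Sasajima and Ohmoto [SO] computed them in low codimension for $(m,n)=(2,2),(2,3),(3,3)$ by Rimányi's restriction method [Ri], and used them to count singular projections. Pissolato [Pi] treats parametrized curves.
- For *contact types of multi-germs*, universal formulae were proposed by Kazarian [K1], after Kleiman's multiple-point theory [Kl]. Ohmoto [O] proved their existence in the target, with rational coefficients, by algebraic cobordism; see also [BS].

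Contact equivalence does not see the relative position of the branches, so neither theory covers tangency. For unstable multi-germs, the results I know concern maps between curves [KL] and projections in $3$-space [Pe, KST].

Our first result removes all restrictions on the type.

**Existence (Theorem 2.3).** *Every $\mathcal A$-invariant algebraic class of multi-jets, for any $m$, $n$ and any number of branches, has a universal integral formula in Chow groups. In the target it is a polynomial in the classes $c_i(F)$ and the direct images of monomials in the classes $c_i(E)$.*

The proof also determines the formula from finitely many multidegrees, without normal forms or quasi-homogeneity.

Our second result is explicit. Mather attaches to a multi-germ $g$ a linear map $\omega_g$, which is onto exactly when $g$ is stable. Let $\Sigma^j_\mu$ be the class of multi-germs of corank at most one, with branches of multiplicities $\mu=(k_1,\dots,k_r)$ and with $\dim\operatorname{coker}\omega_g=j$.

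**Closed formula (Theorem 2.6).** *For families of corank at most one, the classes of all $\Sigma^j_\mu$, for all $m\le n$, are given by the logarithm of one hypergeometric series.*

The case $j=1$ covers every instability of a generic one-parameter family of corank one. For $m\ge n$ we also compute the total class of the unstable points, in any corank (Theorem 2.10). For other individual types we obtain an algorithm and no closed formula.

In §3 we apply the results to projections. For example, we find the degrees of all five hypersurfaces of singular viewpoints of a surface in $\mathbb P^4$.

## 2. Thom polynomials for $\mathcal A$-types of multi-germs

### 2.1. Universal classes of loci of prescribed multi-local types

Varieties are quasi-projective over $\mathbb C$. We use the refined Gysin maps of [F, Ch. 6].

A *family* is a morphism $f:X\to Y$ over a smooth base $B$, where $X$ and $Y$ are smooth over $B$ of relative dimensions $m$ and $n$. Write $X^r_B$ and $X^r_Y$ for the fibre powers.

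**Definition 2.1.** An *$\mathcal A$-type with $r$ branches* is a locally closed, pure-dimensional subvariety $\eta\subset J^\nu(m,n)^r$, $\nu\ge1$, invariant under $r$ independent coordinate changes of the source and one common coordinate change of the target. The locus $\eta(f)\subset X^r_Y$ consists of the tuples of distinct points at which the fibrewise multi-jet of $f$ lies in $\eta$.

Let $P$ be a partition of $\{1,\dots,r\}$. It defines a diagonal $X^P_B\subset X^r_B$, with one point $x_I$ for each block $I$. Let $X^{(P)}$ be the open part where these points are distinct. Put $E_I=E_{x_I}$ and
$$\mathcal R_P=\mathbb Z[c_i(E_I),\,c_j(F)]_{I\in P,\ i\le m,\ j\le n}.$$
The small diagonal $\delta:Y\to Y\times_BY^P_B$ has normal bundle $F^{\oplus P}$. It defines
$$[X^P_Y]^{\rm vir}=\delta^![Y\times_BX^P_B]\in A_*(X^P_Y).$$
Let $\Delta_P:X^P_Y\to X^r_Y$ be the inclusion.

To control colliding points we use Hilbert schemes, as in [Re, O]. Put $L=r\binom{m+\nu}{m}$. Sending $r$ distinct points to the union of their $\nu$-th infinitesimal neighbourhoods gives a map to $\operatorname{Hilb}^L(X/B)$. Let $H$ be the closure of its graph. The projection $\pi:H\to X^r_B$ is proper. A point $h\in H$ gives a scheme $Z_h$ with support $\{x_1,\dots,x_r\}$, whose ideal at $x_i$ contains $\mathfrak m_{x_i}^L$.

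Let $V$ be the scheme of triples $(h,y,\varphi)$, where $(h,y)\in H\times_BY$ lies over $b$ and $\varphi:Z_h\to Y_b$ is a morphism. It is smooth over $H\times_BY$ of relative dimension $nL$. Let $V_0\subset V$ be defined by $\varphi(x_i)=y$ for all $i$.

The family gives a section $s_f(h,y)=(h,y,f|_{Z_h})$, which is a regular embedding. We obtain
$$f^\sharp=\pi_*s_f^!:A_*(V_0)\longrightarrow A_*(X^r_Y).$$
Over distinct points, $V_0$ is the bundle of multi-jets. Let $\langle\eta\rangle\subset V_0$ be the closure of its subbundle with fibre $\eta$.

Call $f$ *admissible* for $\eta$ if $s_f^{-1}\langle\eta\rangle$ is generically reduced, has pure dimension $\dim\langle\eta\rangle-nL$, and contains $\eta(f)$ as a dense subset. In that case $f^\sharp\langle\eta\rangle=[\overline{\eta(f)}]$ by [F, Prop. 7.1].

Call $f$ *$L$-versal* if, for every set $S\subset f^{-1}(y)$ of at most $r$ points, the multi-germ $g=(f_b,S)$ satisfies
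$$\theta(g)=tg(\theta_S)+\omega g(\theta_y)+\frac{\partial f}{\partial b}(T_bB)+\mathfrak m_S^L\,\theta(g).$$
Here $\theta(g)$ is the module of vector fields along $g$, $tg(\xi)=dg\circ\xi$ and $\omega g(\xi)=\xi\circ g$.

We shall use the following *local product structure*. Choose fibre coordinates near $y$ and near the distinct points among the $x_i$, the latter with disjoint images in $\mathbb C^m$. They identify $H$, $V$ and $V_0$, analytically locally, with the products of $B$ and the corresponding spaces for the model
$$B=\mathrm{pt},\qquad X=\mathbb C^m,\qquad Y=\mathbb C^n.\tag{1}$$

**Lemma 2.2.** *An $L$-versal family is admissible. If $f$ is admissible and $B\to B'$ is smooth, then the restriction of $f$ over a general fibre is admissible.*

*Proof.* Work near a point of $s_f^{-1}(V_0)$, in product coordinates. Let $\Theta$ parametrize the polynomial coordinate changes $(\alpha,\beta)$ of degree $<L$ at $S$ and at $y$ that are close to the identity. Consider the map to the space $V$ of the model (1),
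$$\tilde s(h,y,b,\alpha,\beta)=(h,\,y,\,\beta f_b\alpha^{-1}|_{Z_h}).$$
Its source and target are smooth over the space of pairs $(h,y)$. By versality it is submersive along the fibres, so it is smooth. Hence $\tilde s^{-1}\langle\eta\rangle$ is reduced of the expected dimension, and its part of type $\eta$ is dense.

Invariance of $\langle\eta\rangle$ gives $\tilde s^{-1}\langle\eta\rangle\cong s_f^{-1}\langle\eta\rangle\times\Theta$. This proves the first assertion. The second holds because the three conditions pass to a general fibre in characteristic zero. ∎

**Theorem 2.3 (Thom polynomials of multi-germs).** *For every $\mathcal A$-type $\eta$ with $r$ branches there are unique polynomials $R_P\in\mathcal R_P$ such that*
$$[\overline{\eta(f)}]=\sum_P\Delta_{P*}\big(R_P\cap[X^P_Y]^{\rm vir}\big)\quad\text{in }A_*(X^r_Y)\tag{2}$$
*for all admissible families. For an arbitrary family, the right side equals $f^\sharp\langle\eta\rangle$.*

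*If $f$ is proper, the direct image $n_\eta(f)\in A^*(Y)$ of (2) is obtained from $\sum_PR_P$ by replacing each monomial $\chi(F)\prod_I\chi_I(E_I)$ by $\chi(F)\prod_If_*\chi_I(E)$.*

For the proof we enlarge the class of cycles $\langle\eta\rangle$ until it admits an induction on $P$.

Let $G_P$ be the connected group of $L$-jets of coordinate changes at the points $x_I$ and $y$. Fibrewise coordinate jets form a $G_P$-torsor over $X^P_B\times_BY$. Over $X^{(P)}\times_BY$, the reduced parts of $H\times_BY$ and of $V_0$ are associated with this torsor. Denote their fibres by $H_P$ and $V_P$.

The variety $H_P$ is projective. The equivariant map $V_P\to H_P$ is a vector bundle with fibre $\operatorname{nil}(\mathcal O_Z)\otimes\mathbb C^n$, although the action on it is not linear.

An *auxiliary bundle* $U$ is a direct sum of copies of $F$ and of the fibrewise jet bundles $\mathfrak m_{x_i}/\mathfrak m_{x_i}^{L+1}$ and $\mathfrak m_y/\mathfrak m_y^{L+1}$. Over $X^P_B\times_BY$ it is associated with a representation $U_P$ of $G_P$.

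For an invariant irreducible closed subvariety $\zeta\subset V_P\times U_P$, let $\langle\zeta\rangle$ be the closure of the associated bundle in the total space of $U$ over $V_0$. An integral combination of such cycles, with coefficients independent of the family, is called *natural*. It is *deeper than $P$* if it involves only partitions strictly coarser than $P$.

Consider the special case $\zeta=V_P\times_{H_P}\gamma$, where $\gamma\subset H_P\times U_P$ is invariant, irreducible and closed. Let $\Gamma$ be the closure of the bundle with fibre $\gamma$, in the total space of $U$ over $H\times_BY$. Let $V_\Gamma$ be the pull-back of $V$ to $\Gamma$. There is an evaluation map
$$\mathrm{ev}=\big(y,(\varphi(x_I))_{I\in P}\big):V_\Gamma\to Y\times_BY_B^P.$$
The normal cone $C$ of $\mathrm{ev}^{-1}\delta(Y)$ in $V_\Gamma$ lies in the total space of $U\oplus F^{\oplus P}$ over $V_0$.

**Lemma 2.4.** *The following cycles are natural and deeper than $P$:*

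*(a) $\operatorname{div}_{\langle\zeta\rangle}(q)-\langle\operatorname{div}q\rangle$, for any $\zeta$ and any nonzero invariant rational function $q$ on $\zeta$;*

*(b) $[C]-\langle\zeta\times(\mathbb C^n)^P\rangle$, for $\zeta=V_P\times_{H_P}\gamma$.*

*Proof.* Both cycles lie over $X^P_B$ and vanish over $X^{(P)}$. For (b), this is because evaluation at distinct points is smooth relative to $\Gamma$.

Closures, divisors and cycles of normal cones can be computed analytically, and they commute with products by $B$. It therefore suffices to treat the model (1). There the cycle in question, say $\beta$, is algebraic and invariant under all local biholomorphisms of source and target.

Let $Q$ be a finest partition whose stratum meets the support of $\beta$. Local biholomorphisms act transitively on $X^{(Q)}\times Y$, and the stabilizer of a point acts on the fibre through $G_Q$. So over this stratum $\beta$ is associated with a $G_Q$-invariant cycle in the fibre. The components of that cycle are invariant because $G_Q$ is connected. Subtract the corresponding natural cycle, which is again invariant, and repeat. ∎

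*Proof of Theorem 2.3.* Let $0^!$ denote intersection with the zero section of an auxiliary bundle. We show that $f^\sharp0^!\langle\zeta\rangle$ has a universal expression of the form (2) for every $\zeta\subset V_P\times U_P$. The finest partition with $U=0$ then gives existence. By induction, we may ignore natural cycles deeper than $P$.

*Step 1: reduction to the special case.* Replacing $U$ by $U\oplus U'$ and $\zeta$ by $\zeta\times U_P'$ does not change $0^!\langle\zeta\rangle$.

Let $U^\circ\subset U_P$ be the open set where the listed jets contain a coordinate system at each $x_I$ and at $y$. The quotient map $U^\circ\to U^\circ/G_P$ is a Zariski locally trivial torsor. After enlarging $U$ we may assume
$$\dim\big(V_P\times(U_P\setminus U^\circ)\big)<\dim\zeta.$$
This is the algebraic Borel construction of [EG].

The map $(V_P\times U^\circ)/G_P\to(H_P\times U^\circ)/G_P$ is a locally trivial fibration in affine spaces. So pull-back is surjective on Chow groups [F, Prop. 1.9], and
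$$[\zeta]=\sum_ia_i[V_P\times_{H_P}\gamma_i]+\sum_j\operatorname{div}q_j.$$
Here the $a_i$ are integers, the $\gamma_i$ are invariant, and the $q_j$ are invariant rational functions on invariant subvarieties. This equality of cycles holds over $U^\circ$, and hence everywhere by the dimension bound. By Lemma 2.4(a), we may assume $\zeta=V_P\times_{H_P}\gamma$.

*Step 2: the special case.* By definition $0^![C]=0^!\delta^![V_\Gamma]$. By Lemma 2.4(b), it suffices to compute $f^\sharp$ of this class.

Gysin maps commute with each other and with proper direct images. Also $s_f^![V_\Gamma]=[\Gamma]$, because $V_\Gamma\to\Gamma$ is smooth. Therefore
$$f^\sharp0^!\delta^![V_\Gamma]=\Delta_{P*}\,\delta^!\,0^!\pi_*[\Gamma].$$
The cycle $\pi_*[\Gamma]$ is associated, over all of $X^P_B\times_BY$, with the direct image of $[\gamma]$ in $U_P$. Let $R$ be the class of this direct image in $A^*_{G_P}(U_P)=\mathcal R_P$. The right side is then $\Delta_{P*}(R\cap[X^P_Y]^{\rm vir})$, as required.

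The assertion about $n_\eta(f)$ follows from the compatibility of $\delta^!$ with direct images.

*Step 3: uniqueness.* Fix $P$. Let $B$ be the space of polynomial maps $P\times\mathbb C^m\to\mathbb C^n$ of degree $<rL$. By interpolation, the universal family over $B$ is $L$-versal. Formula (2) holds equivariantly for the diagonal torus $T$ of $GL_m^P\times GL_n$, because its Borel approximations are again $L$-versal families.

Push (2) forward to $X^r_B\times_BY$. Restrict to the component where $x_i$ lies in the copy of $\mathbb C^m$ labelled by the block of $i$. This component is an affine space. Writing $\mathrm{eu}$ for the Euler class, we get
$$\frac{[\overline{\eta(f)}]_T}{\prod_{I\in P}\mathrm{eu}(E_I)^{|I|}}=\sum_{Q\text{ refining }P}R_Q\prod_{J\in Q}\frac{\mathrm{eu}(F)}{\mathrm{eu}(E_J)},\tag{3}$$
where $E_J=E_I$ for $J\subset I$. This determines $R_P$ from the polynomials of the finer partitions. ∎

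**Remark 2.5.** The numerator on the left of (3) is the multidegree of an affine variety. It can be computed from equations for $\eta$ by saturation and a Gröbner basis. Thus (3) is an algorithm for every $\mathcal A$-type, including types with moduli and types that are not quasi-homogeneous.

### 2.2. Multi-germs of corank one and the closed formula

For a multi-germ $g$, put
$$N(g)=\theta(g)\big/\big(tg(\theta_S)+g^*\mathfrak m_0\cdot\theta(g)\big).$$
Constant vector fields define a linear map $\omega_g:\mathbb C^n\to N(g)$. Mather's criterion [M] says that $g$ is stable if and only if $\omega_g$ is onto.

Let $\ell=n-m\ge0$. We say that $g$ has type $\mu=(k_1,\dots,k_r)$ if its $i$-th branch has local algebra $\mathbb C[z]/(z^{k_i})$. Put
$$k=\sum k_i,\qquad \rho=\dim N(g)=(\ell+1)k-r.$$
For $j\ge\max(0,\rho-n)$, let $\Sigma^j_\mu$ consist of the multi-germs of type $\mu$ with $\dim\operatorname{coker}\omega_g=j$. We shall see that it is empty or of pure codimension $\rho+j(n-\rho+j)$ in the target.

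Take variables $a,w_0,\dots,w_\ell$ and a series $\psi(x)=1+\psi_1x+\psi_2x^2+\cdots$ with indeterminate coefficients. Define
$$\Phi_\mu=r!\sum_{r_0+\dots+r_\ell=r}\frac{\displaystyle\prod_{\alpha=0}^\ell\Big(\prod_{i=0}^{k+r-r_\alpha-1}(w_\alpha-ia)\prod_{i=0}^{k-r_\alpha-1}\psi(w_\alpha-ia)\Big)}{\displaystyle\prod_{\alpha,\beta=0}^\ell\ \prod_{i=0}^{r_\beta-1}\big(w_\alpha-w_\beta+(r_\alpha-i)a\big)}.\tag{4}$$
With $t^\mu=t_{k_1}\cdots t_{k_r}$, and summing over all nonempty sequences $\mu$, define $\Lambda_\mu$ by
$$\Phi=1+\sum_\mu\Phi_\mu\frac{t^\mu}{r!},\qquad\log\Phi=\frac{w_0\cdots w_\ell}{a}\sum_\mu\Lambda_\mu\frac{t^\mu}{r!}.\tag{5}$$

For a bundle $N$, let $\psi(N)$ be the product of $\psi$ over its Chern roots. Its coefficients in the $\psi_i$ are the monomial symmetric functions of the roots. So a linear functional on characteristic classes of $N$ is determined by its value on $\psi(N)$.

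**Theorem 2.6.** *(i) Every coefficient of $\Lambda_\mu$ in the $\psi_i$ is a rational polynomial in the classes $\bar c_i$ defined by*
$$\sum\bar c_i=\frac{(1+w_0)\cdots(1+w_\ell)}{1+a}.$$

*(ii) Let $f$ be a proper family of corank at most one, admissible for $\Sigma^j_\mu$. Substitute $\bar c_i=c_i(f^*F-E)$, and define an $A^*(Y)$-linear functional on characteristic classes of a formal bundle $N$ by*
$$\{\psi(N)\}_\mu=\sum_P\prod_{I\in P}f_*\Lambda_{\mu|I}.$$
*Then, in $A^*(Y)_{\mathbb Q}$,*
$$n_{\Sigma^j_\mu}(f)=\{D_j\}_\mu,\qquad D_j=\det\big(c_{n-\rho+j+v-u}(F^*-N^*)\big)_{1\le u,v\le j}.\tag{6}$$

We first give (4) a geometric meaning. Put
$$\mathcal P=\mathbb C[z]^{\ell+1},\qquad p=\prod(z-z_i)^{k_i},\qquad p_0=\prod(z-z_i).$$
Let $W_\mu$ parametrize the points $(z_i)\in\mathbb C^r$ together with chains of $\mathbb C[z]$-submodules of $\mathbb C(z)^{\ell+1}$,
$$p\mathcal P=M_0\subset M_1\subset\dots\subset M_r=M,\qquad M_i/M_{i-1}\cong\mathbb C[z]/(z-z_i).$$
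This is a tower of $\mathbb P^\ell$-bundles over $\mathbb C^r$. We have $p_0M\subset p\mathcal P\subset M\subset\mathcal P$. The quotients $N=\mathcal P/M$ and $N'=\mathcal P/p_0M$ are vector bundles, and $N$ has rank $\rho$.

Let a torus act with weight $w_\alpha-ia$ on $z^ie_\alpha$. Then
$$\Phi_\mu=\int_{W_\mu}\mathrm{eu}(N')\,\psi(N),\tag{7}$$
where the integral means direct image to $\mathbb C^r$ followed by division by $a^r$.

To see this, send a chain to $p^{-1}M$. This is a proper map of degree $r!$ to the smooth Quot scheme of modules containing $\mathcal P$ with colength $r$. The equivariant $K$-classes of $N$ and $N'$ are pulled back from that scheme. Its fixed points are $\bigoplus_\alpha z^{-r_\alpha}\mathbb C[z]e_\alpha$, and the tangent weights there are the factors of the denominator in (4). The weights of $N'$ and $N$ give the numerator. Localization proves (7).

*Proof of Theorem 2.6(i).* We argue coefficientwise in the $\psi_i$. By (7), $a^r\Phi_\mu$ is a polynomial, symmetric in the $w_\alpha$.

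We claim that $\log\Phi$ has at most a simple pole in $a$. This is the usual cluster expansion argument. The factors with $\alpha=\beta$ in the denominator of (4) multiply to $a^r\prod r_\alpha!$. So $a^r\Phi_\mu$ is a sum over assignments of labels $\alpha_1,\dots,\alpha_r$ to the $r$ points, where $r_\alpha$ counts the points with label $\alpha$.

Expand the logarithm of a summand in powers of $a$. The summand becomes a product of one-point factors times $\exp\sum_{e\ge1}a^eQ_e$. Here $Q_e$ is a polynomial of degree at most $e+1$ in $k,r_0,\dots,r_\ell$, without constant term.

Each of these variables is a sum over the points. So the exponential factors as $\prod_S(1+\varepsilon_S)$ over the nonempty subsets $S$ of points, where $\varepsilon_S$ depends only on the data $(k_i,\alpha_i)_{i\in S}$ and is $O(a^{|S|-1})$. Taking $\log\Phi$ retains the connected hypergraphs. For these, $\sum(|S|-1)\ge r-1$, which proves the claim.

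If some $w_\alpha=0$, then $\Phi=1$. Hence $\Lambda_\mu$ is a polynomial in $w$ and $a$.

If $w_0=a$, every term of (4) vanishes except the one with $k=r=r_0=1$. Then
$$\Phi=1+t_1\prod_{\alpha\ge1}w_\alpha\psi(w_\alpha),$$
so $\Lambda_\mu|_{w_0=a}$ is independent of $a$. By Stembridge's theorem [St], a polynomial symmetric in $w$ with this cancellation property is a polynomial in the sums $\sum_\alpha w_\alpha^i-a^i$. Equivalently, it is a polynomial in the $\bar c_i$. ∎

For (ii) we need test families. Fix $P$ and, for each block $I$, a subset $K_I\subset\{1,\dots,n\}$ of size $m-1$. On the $I$-th copy of $\mathbb C^m$ consider the maps
$$(u,z)\longmapsto(u,g_I(u,z))\in\mathbb C^{K_I}\times\mathbb C^{K_I^c}.\tag{8}$$
Let the $g_I$ run through all polynomial maps up to a sufficiently large degree. This family is $L$-versal. It is equivariant for a torus with
$$c(F)=\prod_{s=1}^n(1+v_s),\qquad c(E_I)=(1+a_I)\prod_{s\in K_I}(1+v_s).\tag{9}$$
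For the block $I$ we take $a=a_I$, and the $w_\alpha$ are the $v_s$ with $s\notin K_I$.

**Lemma 2.7.** *For the family (8) and $\eta=\Sigma_\mu^j$, the left side of (3) is*
$$\int_W\mathrm{eu}(N')\,D_j,$$
*where $W=\prod_IW_{\mu|I}$, and $N$ and $N'$ are the direct sums over the blocks.*

*Proof.* We suppress the index $I$. For $y=(u,u')\in\mathbb C^K\times\mathbb C^{K^c}$, put $\gamma(z)=g(u,z)-u'$. Let $D\subset W\times\mathbb C^n\times B$ be the zero scheme of the section $\gamma$ of $N'$. It is an affine bundle over $W\times\mathbb C^n$. In particular it is smooth and irreducible, with class $\mathrm{eu}(N')$.

Let $D^\circ$ be the dense open set where, within each block, the $z_i$ are distinct and $\gamma$ vanishes at $z_i$ to order exactly $k_i$. There
$$M=p\mathcal P+\mathbb C[z]\gamma'.$$
So the proper map $D\to X^r_B\times_BY$ given by $x_i=(u,z_i)$ identifies $D^\circ$ with the locus of type $\mu$. It also identifies $N$ with Mather's normal space. Mather's map becomes
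$$\omega(\xi)=\xi_{K^c}-\partial_ug\cdot\xi_K\pmod M,$$
and this formula defines $\omega:F\to N$ on all of $D$.

We show that $\omega$ is generic, including along $D\setminus D^\circ$. Both $\omega$ and $D^\circ$ depend only on the data
$$(z_i,\ M_\bullet,\ \gamma\bmod p^2,\ \lambda=\partial_ug\bmod p).$$
The variety $D$ is smooth over the variety $D'$ of these data.

For each block, take pairs $A\in GL_{\ell+1}(\mathbb C[z]/p^2)$ and $\epsilon\in\operatorname{Hom}(\mathbb C^K,\mathcal P/p\mathcal P)$. They form a smooth group scheme $\mathcal G$ over $\mathbb C^r$, acting on $D'$ by
$$(M_\bullet,\gamma,\lambda)\longmapsto(AM_\bullet,A\gamma,A\lambda+\epsilon).$$
The action preserves the conditions defining $D^\circ$. After identifying the normal spaces by $A^{-1}$, the transformed map $\omega$ is
$$\xi\longmapsto A^{-1}\xi_{K^c}-(\lambda+A^{-1}\epsilon)\xi_K.$$
At every point of $D'$ this is a submersion from the fibre of $\mathcal G$ to $\operatorname{Hom}(F,N)$.

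Pull back the degeneracy scheme $\{\dim\operatorname{coker}\omega\ge j\}$ by the smooth surjective action map $\mathcal G\times_{\mathbb C^r}D'\to D'$. The result is smooth over the universal determinantal variety in the bundle $\operatorname{Hom}(F,N)$ on $D'$. Hence the degeneracy scheme is reduced and of pure codimension $j(n-\rho+j)$, or empty. Moreover, the points of $D^\circ$ with cokernel of dimension exactly $j$ are dense in it.

It therefore maps birationally onto $\overline{\Sigma^j_\mu(f)}$, and its class is $D_j\cap[D]$ by the Thom–Porteous formula. The equations $u_i=u$ contribute the factors of $\mathrm{eu}(E_I)^{|I|}$ other than $a_I^{|I|}$. This gives the stated integral. ∎

Every multi-germ of corank at most one can be put in the form (8), with $P$ the finest partition. So the proof also establishes the codimension stated above.

**Lemma 2.8.** *Suppose that $R\in\mathcal R_P\otimes\mathbb Q$ vanishes under all substitutions (9). Then $R$ acts as zero on $A_*(X^P_Y)_{\mathbb Q}$ for every family of corank at most one.*

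*Proof.* Let $\Omega\subset\operatorname{Hom}(\mathbb C^m,\mathbb C^n)^P$ be the set of tuples of maps of corank at most one. It suffices to prove that $R=0$ in the rational equivariant Chow ring of $\Omega$ for $GL_m^P\times GL_n$. By the splitting principle we may replace $GL_n$ by its diagonal torus.

Decompose $\Omega$ according to the ranks of the maps and the Schubert cells containing their images. Each piece is an equivariant vector bundle over the orbit of a tuple of coordinate maps. Its equivariant Chow ring is a polynomial ring. Restriction to it is given by (9), with $a_I$ specialized to a further $v_s$ when the rank is $m$. So $R$ restricts to zero on each piece.

The normal Euler classes are products of nonzero weights $v_s-v_{s'}$ and $v_s-a_I$. By the localization sequence and the self-intersection formula, restriction to all the pieces is injective. ∎

*Proof of Theorem 2.6(ii).* Write $D_j$ as a linear combination, over $\mathbb Z[c_i(F)]$, of coefficients of $\psi(N)$. Let $R'_Q$ be the same combination of coefficients of $\prod_{J\in Q}\Lambda_{\mu|J}(F-E_J)$.

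Under (9) we have $\mathrm{eu}(F)/\mathrm{eu}(E_I)=w_0\cdots w_\ell/a$. Lemma 2.7, together with (7) and (5), shows that (3) holds for the families (8) with $R'_Q$ in place of $R_Q$. It also holds with $R_Q$, by the argument of Step 3.

By induction from the finest partition, $R_P-R_P'$ vanishes under all substitutions (9). By Lemma 2.8 we may replace $R_P$ by $R_P'$ in (2). Taking the direct image to $Y$ gives (6). ∎

The unstable strata have codimension at least $n+j$ in the target, and codimension exactly $n+1$ when $j=1$. So the $\Sigma^1_\mu$ are the instabilities of generic one-parameter families. For them the series simplifies.

**Corollary 2.9.** *Take $\psi(x)=(1-x)^{-1}$. Under the assumptions of Theorem 2.6, $n_{\Sigma^1_\mu}(f)$ is the part of degree $n+1$ of*
$$c(F^*)\sum_P\prod_{I\in P}f_*\Lambda_{\mu|I}.$$
*If $\ell\ge1$, then for this $\psi$,*
$$\Phi_\mu=\prod_{i=1}^r\frac{1-ia}{a}\ \prod_{\alpha=0}^\ell\prod_{i=0}^{k-1}\frac{w_\alpha-ia}{1-w_\alpha+ia}.\tag{10}$$

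*Proof.* The first assertion is (6) for $j=1$.

For the second, put $u_\alpha=w_\alpha-ka$ and divide (4) by the double product in (10). The numerator of each summand becomes
$$\prod_\alpha\Big(\prod_{i=0}^{r-r_\alpha-1}(u_\alpha-ia)\prod_{i=1}^{r_\alpha}(1-u_\alpha-ia)\Big).$$
The resulting expression is $\int_{W_\mu}\mathrm{eu}(p\mathcal P/p_0M)\,c((M/p\mathcal P)^*)$, so it is polynomial in the $u_\alpha$.

As a function of $u_0$, each numerator has degree $r$, and each denominator has degree $r+(\ell-1)r_0\ge r$. The expression is thus bounded as $u_0\to\infty$, and so is independent of $u_0$. At $u_0=0$ only the term $r_0=r$ survives. It gives $a^{-r}\prod_{i=1}^r(1-ia)$. ∎

Table 1 lists the terms needed for $(m,n)=(1,2)$ and $(2,3)$.

| $\mu$ | $\Lambda_\mu$ up to degree $3$ |
|---|---|
| $(1)$ | $1+\bar c_1+(\bar c_1^2-\bar c_2)+(\bar c_1^3-2\bar c_1\bar c_2+\bar c_3)$ |
| $(2)$ | $\bar c_2+(2\bar c_1\bar c_2+\bar c_3)$ |
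| $(1,1)$ | $-\bar c_1-(2\bar c_1^2+3\bar c_2)-(3\bar c_1^3+5\bar c_1\bar c_2+3\bar c_3)$ |
| $(2,1)$ | $-2(\bar c_1\bar c_2+\bar c_3)$ |
| $(1,1,1)$ | $2(\bar c_1^2+\bar c_2)+6(\bar c_1^3+4\bar c_1\bar c_2+3\bar c_3)$ |
| $(1,1,1,1)$ | $-6(\bar c_1^3+3\bar c_1\bar c_2+2\bar c_3)$ |

*Table 1. The series $\Lambda_\mu$ for $\ell=1$ and $\psi=(1-x)^{-1}$.*

For $(m,n)=(2,3)$ and $\mu=(2)$, the class in the source is $2\bar c_1\bar c_2+\bar c_3-c_1'\bar c_2$. This is the polynomial $Tp_{\mathcal A}(B_1)$ of [SO].

**Remark (earlier formulae).** For $j=0$, formula (6) concerns stable multi-singularities of corank one. That case belongs to Kleiman [Kl] and Kazarian [K2], from whose work I take the idea of using the logarithm of a local series. An exponential structure for Segre–Schwartz–MacPherson classes of stable multi-singularities appears in [KR].

### 2.3. The total class of the unstable points

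For $m\ge n$, all instabilities can be counted together, in any corank. Suppose that the critical locus of $f$ is finite over $Y$, and put
$$\mathcal N=\operatorname{coker}(df:E\to f^*F),\qquad\mathcal T=\operatorname{coker}(F\to f_*\mathcal N).$$
The fibre of $\mathcal T$ at $y$ is $\operatorname{coker}\omega_g$, where $g$ is the multi-germ at the critical points over $y$. So $\mathcal T$ is supported exactly on the unstable points.

**Theorem 2.10.** *Every component of $\operatorname{Supp}\mathcal T$ has codimension at most $n+1$. If all components have codimension $n+1$, then the cycle of $\mathcal T$ has class*
$$[\mathcal T]=(-1)^{n+1}c_{n+1}(F-f_*\mathcal N).$$
*For proper $f$ it is computed from $\operatorname{ch}f_*\mathcal N=f_*(\operatorname{ch}\mathcal N\cdot\operatorname{td}(E-F))$ and*
$$\mathcal N=F-E+\sum_{i=0}^{m-n-1}(-1)^i\,\textstyle\bigwedge^{n+1+i}E\otimes S^iF^*\otimes\det F^*.$$

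*Proof.* By Sard's theorem and finiteness, the critical locus has dimension at most $\dim Y-1$. It therefore has the expected codimension $m-n+1$, and the Buchsbaum–Rim complex resolves $\mathcal N$. This gives the last formula and shows that $\mathcal N$ is Cohen–Macaulay. Hence $f_*\mathcal N$ has projective dimension at most one.

Choose a vector bundle $G_0$ surjecting onto $f_*\mathcal N$. The kernel $G_1$ of $F\oplus G_0\to f_*\mathcal N$ is locally free of rank $n+\operatorname{rk}G_0$, and $\mathcal T=\operatorname{coker}(G_1\to G_0)$. The determinantal bound gives the assertion on codimension.

In the case of equality, the length of this cokernel at each generic point equals the colength of the ideal of maximal minors [BR]. The Thom–Porteous formula gives $[\mathcal T]=c_{n+1}(G_1^*-G_0^*)$. Finally $G_1-G_0=F-f_*\mathcal N$, and Grothendieck–Riemann–Roch applies. ∎

This is a global form of the determinantal approach to $\mathcal A_e$-codimension of Damon and Mond [DM, D].

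## 3. Counting multi-singular projections

### 3.1. Varieties of codimension at least two

Let $M\to\mathbb P^{n+1}$ be an immersion of a smooth projective $m$-fold, with $\ell=n-m\ge1$. Its projections from points off the image have corank at most one. The viewpoints giving a multi-germ of type $\Sigma^j_\mu$ have expected codimension
$$e=\rho+j(n-\rho+j)-n.$$
Suppose $1\le e\le\ell$, which always holds for $j=1$. A general $e$-plane $B$ misses $M$. Projection from its points gives a proper family
$$f:M\times B\longrightarrow Y=\mathbb P\big(\mathbb C^{n+2}/\mathcal O_B(-1)\big).$$

This family is admissible when $M$ is a general complete intersection of sufficiently high degrees. If $n+1\ge2m$, it is also admissible for any $M$ immersed by general sections of a sufficiently high power of an ample bundle. Indeed, varying the equations or the sections realizes all normal deformations modulo $\mathfrak m_S^L$, so Lemma 2.2 applies.

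Let $b$ be the hyperplane class of $B$ and let $h=c_1(\mathcal O_Y(1))$. Then $f^*h$ is the hyperplane class of $M$.

**Theorem 3.1.** *Suppose the family is admissible. The degree of the locus of viewpoints of type $\Sigma^j_\mu$, each counted once for every ordered tuple producing it, is obtained from (6) by the substitutions*
$$c(F)=\frac{(1+h)^{n+2}}{1+h-b},\qquad f_*\alpha=\deg\alpha\cdot\sum_{s=0}^{\ell+i}b^sh^{\ell+i-s}\quad(\alpha\in A^i(M)),$$
*and*
$$\int b^eh^n=1,\qquad\int b^{e-1}h^{n+1}=-1,\qquad\int b^{e-s}h^{n+s}=0\quad(s\ge2).$$

*Proof.* The formula for $c(F)$ comes from the relative Euler sequence. The integrals are the Segre classes of $\mathbb C^{n+2}/\mathcal O_B(-1)$.

The universal line over $Y$ is the blow-up of $\mathbb P^{n+1}\times B$ along the diagonal. It is the projectivization of a rank two bundle whose dual has Chern roots $b$ and $h$. Since $M\times B$ misses the diagonal, $f_*\alpha$ is $\deg\alpha$ times the direct image of the $(\ell+1+i)$-th power of the hyperplane class. That direct image is the stated sum. ∎

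For a curve of degree $d$ and genus $g$ in $\mathbb P^3$, Table 1 gives the following degrees for $\mu=(2),(1,1),(1,1,1)$, after division by the number of orderings:
$$2(d+g-1),\qquad2(d-3)(d+g-1),\qquad\tfrac13(d-1)(d-2)(d-3)-(d-2)g.$$
These are the classical degrees of the tangential, edge and trisecant surfaces; see [KST].

### 3.2. Surfaces in $\mathbb P^4$

Let $M$ be an immersed surface of degree $d$. As in [SO], let $\xi_1,\xi_2,\xi_{01}$ be the degrees of $c_1(M),c_1(M)^2,c_2(M)$. There are five nonempty strata $\Sigma^1_\mu$. Substituting Table 1 in Theorem 3.1 gives the following.

**Corollary 3.2.** *For a surface whose family of projections is admissible, the five hypersurfaces of singular viewpoints have the degrees in Table 2. Each viewpoint is counted once for every unordered multi-germ producing it.*

| Event | Degree |
|---|---|
| Birth of two crosscaps | $21d-17\xi_1+4\xi_2-2\xi_{01}$ |
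| Tangency of two sheets | $\frac12\big[15d^2-111d+(83-10d)\xi_1+\xi_1^2-17\xi_2+(2d+5)\xi_{01}\big]$ |
| Crosscap on a sheet | $9d^2-42d+(28-5d)\xi_1+(d-6)\xi_2-(d-4)\xi_{01}$ |
| Birth of two triple points | $\frac16\big[18d^3-225d^2+642d-(6d^2-120d+414)\xi_1-3\xi_1^2+(80-15d)\xi_2+(9d-40)\xi_{01}\big]$ |
| Quadruple point | $\frac1{24}\big[3d^4-54d^3+336d^2-648d+(12d^2-150d+378)\xi_1+3\xi_1^2+(16d-66)\xi_2+(30-8d)\xi_{01}\big]$ |

*Table 2. Singular viewpoints of a surface in $\mathbb P^4$.*

As a check, all five expressions vanish for a plane. For an intersection of two quadrics, the last three vanish and the second equals $10$. This is the total degree of the five quadric cones containing the surface.

### 3.3. Primals in $\mathbb P^{n+1}$

Every line of viewpoints meets a hypersurface, so here we work with the projecting lines instead. The degeneracy argument of Lemma 2.7 then becomes simpler.

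Let $\mathcal S$ and $\mathcal Q$ be the universal subbundle and quotient bundle on the Grassmannian of lines. On the $r$-th fibre power of $\mathbb P(\mathcal S)$, let $h_i$ be the hyperplane class of the $i$-th point, and put $\sigma=c_1(\mathcal Q)$. Let $\mathcal V(d;\mu)$ be the bundle of sections of $\mathcal O(d)$ on the divisor $\sum k_ix_i$ of the line. Filtering the divisor gives its Chern roots:
$$dh_i-\sum_{i'<i}k_{i'}(h_i+h_{i'}-\sigma)-s(2h_i-\sigma),\qquad0\le s<k_i.$$
Put $N=\mathcal V(d-1;k_1-1,\dots,k_r-1)$. Its rank is $\rho=k-r$.

**Theorem 3.3.** *Let $M\subset\mathbb P^{n+1}$ be a general hypersurface of degree $d\ge k$, and let all $k_i\ge2$. The closure of the set of pointed lines along which the projection has type $\Sigma^j_\mu$ has class*
$$\mathrm{eu}(\mathcal V(d;\mu))\cdot\det\big(c_{n-\rho+j+v-u}(\mathcal Q^*-N^*)\big)_{1\le u,v\le j}.$$
*If this set has dimension $s\le n$, multiplying by $c_s(\mathcal Q)$ gives the degree of the cycle swept out by the lines.*

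*Proof.* Choose affine coordinates $(u,z)$ in which the projection is $(u,z)\mapsto u$, the line is $u=0$, and $M$ is given by $G(u,z)=0$. The map $\xi\mapsto\partial_\xi G$ identifies the cokernel of the differential of the projection with $\mathcal O_M/(\partial_zG)$. So Mather's map is
$$\omega:\mathcal Q\to N,\qquad\xi\mapsto\partial_\xi G\big|_{\sum(k_i-1)x_i}.$$

Now let $G$ vary. The tuples $(G,l,x_1,\dots,x_r)$ for which $G|_l$ vanishes on $\sum k_ix_i$ form a vector bundle over the space of pointed lines. The map $\omega$ is defined on all of it.

With $l$, the $x_i$ and $G|_l$ fixed, the normal derivatives of $G$ are arbitrary forms of degree $d-1$. So $\omega$ is an arbitrary linear map. Its degeneracy scheme is therefore reduced of the expected codimension, and the points of exact type $\Sigma^j_\mu$ are dense in it. The same holds in the fibre over a general $G$, where the Thom–Porteous formula gives the class.

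Finally, $c_s(\mathcal Q)$ is the class of lines meeting a general linear space of codimension $s+1$. ∎

**Remark 3.4 (classical formulae).** When the determinant is $1$, the theorem is the Euler class computation of contact loci, as in [FJ].

For $n=2$ and $j=1$, the types $(3)$ and $(2,2)$ give $2d(d-2)(3d-4)$ and, after division by $2$, $d(d-2)(d-3)(d^2+2d-4)$. These are the degrees of the parabolic and edge surfaces found by Salmon and Petitjean [Pe, KST].

For $n=3$ and $j=1$, the types $(3),(4),(5)$ correspond to the germs $C,D,A_4$ of [SO]. Their hypersurfaces of viewpoints have degrees
$$5d(d-2)(2d^2-6d+5),\qquad10d(d-3)(2d^2-6d+5),\qquad10d(d-4)(d^2-3d+3).$$

## References

[BS] G. Bérczi and A. Szenes, Multiple-point residue formulas for holomorphic maps, preprint (2021).

[BR] D. Buchsbaum and D. Rim, A generalized Koszul complex II, Trans. Amer. Math. Soc. 111 (1964), 197–224.

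[D] J. Damon, A Bezout theorem for determinantal modules, Compositio Math. 98 (1995), 117–139.

[DM] J. Damon and D. Mond, $\mathcal A$-codimension and the vanishing topology of discriminants, Invent. Math. 106 (1991), 217–242.

[EG] D. Edidin and W. Graham, Equivariant intersection theory, Invent. Math. 131 (1998), 595–634.

[FJ] L. Fehér and A. Juhász, Plücker formulas using equivariant cohomology of coincident root strata, preprint (2023).

[F] W. Fulton, *Intersection Theory*, 2nd ed., Springer (1998).

[K1] M. Kazarian, Multisingularities, cobordisms, and enumerative geometry, Russian Math. Surveys 58 (2003), 665–724.

[K2] M. Kazarian, Morin maps and their characteristic classes, unpublished manuscript.

[KL] M. Kazarian and S. Lando, Thom polynomials for maps of curves with isolated singularities, arXiv:0706.1523.

[Kl] S. Kleiman, Multiple-point formulas I: Iteration, Acta Math. 147 (1981), 13–49.

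[KST] K. Kohn, B. Sturmfels and M. Trager, Changing views on curves and surfaces, arXiv:1707.01877.

[KR] J. Koncki and R. Rimányi, Higher characteristic classes of multisingularity loci, arXiv:2510.14602.

[M] J. Mather, Stability of $C^\infty$ mappings IV, Publ. Math. IHÉS 37 (1969), 223–248.

[O] T. Ohmoto, Universal polynomials for multi-singularity loci of maps, arXiv:2406.12166.

[Pe] S. Petitjean, The enumerative geometry of projective algebraic surfaces and the complexity of aspect graphs, Int. J. Comput. Vision 19 (1996), 261–287.

[Pi] J. V. Pissolato, On Thom polynomials for $\mathcal A$-singularities of parametric curves and degeneracy loci formulas, arXiv:2610.35922.

[Re] J. Rennemo, Universal polynomials for tautological integrals on Hilbert schemes, Geom. Topol. 21 (2017), 253–314.

[Ri] R. Rimányi, Thom polynomials, symmetries and incidences of singularities, Invent. Math. 143 (2001), 499–521.

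[SO] T. Sasajima and T. Ohmoto, Thom polynomials in $\mathcal A$-classification I: counting singular projections of a surface, arXiv:1606.09147.

[St] J. Stembridge, A characterization of supersymmetric polynomials, J. Algebra 95 (1985), 439–444.
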